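\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\def\R{\mathbb R}
\def\eps{\varepsilon}
\def\Leb{\operatorname{Leb}}
\def\vol{\operatorname{vol}}
\def\CP{\mathcal P}
\def\CE{\mathcal E}

\begin{document}
\title[Pesin's formula for foliations]{Pesin's entropy formula for smooth foliations and group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Ruelle's inequality and Pesin's formula for the local geometric entropy of any $C^\infty$ foliation of a closed manifold, and of any $C^\infty$ action of a finitely generated group. No invariant measure is assumed. In codimension at most two we also obtain an integral formula for the entropy of Ghys, Langevin and Walczak. The proof rests on a reparametrization of all the holonomy maps at once.
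\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}

The purpose of this paper is to compute the entropy of a smooth foliation from the derivatives of its holonomy.

For one diffeomorphism, the entropy of an invariant measure is at most the sum of its positive Lyapunov exponents \cite{Ru}, with equality for a smooth invariant measure \cite{Pe}. By the Brin--Katok theorem \cite{BK}, these are statements about the measure of dynamical balls. In the uniformly hyperbolic case they go back to the volume lemma of Bowen and Ruelle \cite{BR}.

Ghys, Langevin and Walczak \cite{GLW} extended topological entropy to foliations and group actions. They count the points that can be separated by some holonomy of length at most $R$. Hurder \cite[\S13]{Hu09} raised the problem of an entropy formula of Margulis--Pesin type for this \emph{geometric entropy}, and noted that it appeared difficult with the available techniques. He also asked under which hypotheses transverse hyperbolicity forces positive entropy \cite[\S1]{Hu09}. We give such a formula for $C^\infty$ foliations of any codimension, and deduce an answer to the second question.

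The closest earlier results are the following. Hurder \cite{Hu88} bounded the relative entropy of the leafwise geodesic flow by transverse exponents; that entropy follows one geodesic at a time. Local entropies of measures for pseudogroups, and variational principles for them, are studied in \cite{Bi,BCV}. Dong and Qiao \cite{DQ} expressed the decay of dynamical balls through Lyapunov exponents for abelian actions with an absolutely continuous or hyperbolic invariant measure. For a single $C^\infty$ map, Kozlovski \cite{Ko} proved an integral formula for topological entropy. Burguet \cite{Bu20} bounded the exponents of Lebesgue typical points by the entropy of their empirical measures.

Two obstacles separate these cases from the general one. First, a foliation need not have a transverse invariant measure, so there is no Oseledets splitting and there are no Pesin charts. Second, a dynamical ball is cut out by exponentially many maps. Applying Yomdin's theory \cite{Y87,Gr} to one map after another gives a doubly exponential number of charts.

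We approximate all these maps by polynomials of bounded degree. Such polynomials lie in a space of bounded dimension, so a bounded number of them controls all the others. We then count the resulting charts with Yomdin's quantitative Sard theorem. For a single map, trees of Yomdin charts weighted by derivatives appear in \cite{Bu24,BOB}, and we borrow that organization.

\subsection{Settings and statement of the results}

Let $M$ be a closed Riemannian manifold and $q\ge1$. We treat two cases together.
\begin{itemize}
\item[(F)] $M$ carries a $C^\infty$ foliation of codimension $q$. A \emph{path} is a rectifiable path $\gamma$ in a leaf, and $Dh_\gamma$ is its linear holonomy on the normal bundle $\nu$.
\item[(G)] $\dim M=q$, and a group $\Gamma$ with a fixed finite symmetric generating set acts by $C^\infty$ diffeomorphisms. A \emph{path from $x$} is an element $g\in\Gamma$, its length is the word length $|g|$, $\nu=TM$, and $Dh_g=Dg(x)$.
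\end{itemize}
Throughout, $R$ is an integer. In case (G) the \emph{dynamical ball} is
$$B_R(x,\eps)=\{y:\ d(gx,gy)<\eps\text{ whenever }|g|\le R\}.$$
In case (F), $y\in B_R(x,\eps)$ if every path $\gamma$ from $x$ of length at most $R$ is \emph{$\eps$-shadowed} from $y$. This means that some continuous leafwise curve $\gamma'$ starting at $y$ satisfies $d(\gamma(t),\gamma'(t))<\eps$ for all $t$. The balls are open; in case (F) this follows from the compactness of the set of such paths with constant speed.

Points $x,y$ are \emph{$(R,\eps)$-separated} if $y\notin B_R(x,\eps)$ or $x\notin B_R(y,\eps)$. Let $s(R,\eps)$ be the largest cardinality of a separated set. The geometric entropy is
$$h=\lim_{\eps\to0}\limsup_{R\to\infty}\frac1R\log s(R,\eps).$$
In \cite{GLW} the curve $\gamma'$ is the orthogonal projection of $\gamma$ to the nearby leaf, which gives the same number. The local entropy of a Borel probability measure $\mu$ is
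$$\overline h_\mu(x)=\lim_{\eps\to0}\limsup_{R\to\infty}-\frac1R\log\mu(B_R(x,\eps)),$$
and $\underline h_\mu(x)$ is defined with $\liminf$.

The role of the unstable Jacobian is played by the inverse volume of the linearized ball. For $v\in\nu_x$ put $\|v\|_R=\sup\|Dh_\gamma v\|$, the supremum being over the paths from $x$ of length at most $R$. Set
$$J_R(x)=\frac{\vol\{v\in\nu_x:\|v\|\le1\}}{\vol\{v\in\nu_x:\|v\|_R\le1\}},\qquad \overline\chi(x)=\limsup_{R\to\infty}\frac1R\log J_R(x),$$
and define $\underline\chi(x)$ with $\liminf$. In case (F) it is enough to use leafwise geodesics, so $J_R$ is continuous. There is $\kappa\ge1$ such that
\begin{equation}\label{growth}
1\le J_R\le J_{R+t}\le e^{q\kappa t}J_R\qquad(t\ge0).
\end{equation}
If $\Gamma=\mathbb Z$ and $x$ is typical for an invariant measure, then $\overline\chi(x)$ is the sum of the absolute values of the Lyapunov exponents.

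\begin{theorem}\label{main}
In both cases (F) and (G) the following hold.
\begin{enumerate}
\item \emph{(Ruelle's inequality.)} For every Borel probability measure $\mu$ on $M$, we have $\overline h_\mu\le\overline\chi$ and $\underline h_\mu\le\underline\chi$ at $\mu$-almost every point.
\item \emph{(Pesin's formula.)} For Lebesgue almost every $x$,
$$\lim_{\eps\to0}\limsup_{R\to\infty}\frac1R\Big|\log\big(\Leb(B_R(x,\eps))\,J_R(x)\big)\Big|=0.$$
In particular $\overline h_{\Leb}(x)=\overline\chi(x)$ and $\underline h_{\Leb}(x)=\underline\chi(x)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{integral}
In both cases,
$$\limsup_{R\to\infty}\frac1R\log\int_MJ_R\,d\Leb\ \le\ h\ \le\ \limsup_{R\to\infty}\frac1R\log\max_MJ_R.$$
If $q\le2$, the first inequality is an equality.
\end{theorem}

We do not know whether this equality holds for $q\ge3$. We make no claim in finite smoothness, where Burguet's inequality for one map already fails \cite{Bu20}.

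Let $\lambda(x)=\limsup_R\frac1R\log\sup\|Dh_\gamma\|$, with the supremum over the paths from $x$ of length at most $R$.

\begin{corollary}\label{cor}
\begin{enumerate}
\item For Lebesgue almost every $x$, we have $\lambda(x)\le\overline h_{\Leb}(x)\le\min\{h,q\lambda(x)\}$. Hence $h>0$ as soon as $\lambda>0$ on a set of positive volume.
\item In case (G), let $M$ be oriented and let $a_1,\dots,a_k$ be real cohomology classes whose degrees add up to $q$. Then
$$\limsup_{R\to\infty}\frac1R\log\max_{|g_1|,\dots,|g_k|\le R}\big|\langle g_1^*a_1\smile\dots\smile g_k^*a_k,[M]\rangle\big|\le h.$$
\end{enumerate}
\end{corollary}

Hurder's hyperbolic set also counts contraction. Contraction alone cannot force entropy, as a north--south map shows. For $\Gamma=\mathbb Z$, the number $h$ is twice the topological entropy, and (2) reduces to Yomdin's theorem on the entropy conjecture.

Yomdin also proved that topological entropy is upper semicontinuous in the $C^\infty$ topology. This part of the theory does not extend.

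\begin{theorem}\label{usc}
There are M\"obius actions of the free group of rank three on the circle, all with $h\ge\frac13\log2$, which converge to an action with $h=0$.
\end{theorem}

\subsection{Adapted partitions}

The main step is to cut $M$ into pieces that behave like dynamical balls of volume $1/J_R$. We write $\CP(x)$ for the atom of a partition $\CP$ containing $x$.

\begin{proposition}\label{part}
For every $\delta>0$ there is $\eps_0>0$ with the following property. For every $\eps>0$ there are a constant $C$ and finite Borel partitions $\CP_R$ of $M$, $R\ge1$, such that:
\begin{enumerate}
\item[(a)] $\CP_R(x)\subset B_R(x,\eps)$ for every $x$;
\item[(b)] $\int_PJ_R\,d\Leb\le C$ for every $P\in\CP_R$;
\item[(c)] $\sum_{P\in\CP_R}(\inf_PJ_R)^{-1}\le Ce^{\delta R}$;
\item[(d)] for every $y\in M$, at most $Ce^{\delta R}$ atoms of $\CP_R$ contain a point $x$ with $y\in B_R(x,\eps_0)$.
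\end{enumerate}
\end{proposition}

Property (d) is the analogue of Buzzi's theorem that $C^\infty$ maps are asymptotically entropy expansive \cite{Buz}.

\subsection{Plan of the proof}

Section \ref{s2} constructs the partitions. In Section \ref{s3} we deduce Theorem \ref{main} from the Borel--Cantelli lemma. Section \ref{s4} proves Theorem \ref{integral} and Corollary \ref{cor}, and Section \ref{s5} gives the example of Theorem \ref{usc}. Appendix \ref{app} states the two results of semi-algebraic geometry that we use, and explains how to read holonomy in charts.

\section{The existence of adapted partitions}\label{s2}

\subsection{Local systems}\label{local}

We give $\R^q$ the maximum norm and put $I=(0,1)^q$. For a $C^r$ map $f$ on $I$, let $[f]_r$ be the supremum of the moduli of all partial derivatives of orders $1,\dots,r$ of its components. Singular values and lengths of curves are Euclidean.

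A \emph{local system} consists of a compact set $X\subset\R^q$, a finite set $S$ of $C^\infty$ diffeomorphisms $s:U_s\to s(U_s)$ between open subsets of $\R^q$, compact sets $K_s\subset U_s$, and numbers $\eta>0$ and $L\ge2$. We require that the closed $3\eta$-neighborhood of $K_s$ lies in $U_s$, and that $\|Ds\|\le L$ there.

A \emph{word} is a finite sequence $w=(s_1,\dots,s_m)$ in $S$, acting as $s_m\circ\dots\circ s_1$. The empty word acts as the identity. For $0\le a\le2\eta$, the word is \emph{$a$-admissible at $x$} if, for each $j$, the point $s_{j-1}\circ\dots\circ s_1(x)$ is within distance $a$ of $K_{s_j}$. Let $W_n^a(x)$ be the set of such words of length at most $n$.

If $W$ is a finite set of words defined at $x$ and containing the empty word, put
$$D(x,W)=\{v:|Dw(x)v|\le1\text{ for all }w\in W\},\qquad J(x,W)=\frac{2^q}{\vol D(x,W)}.$$
Let $J_n^a(x)=J(x,W_n^a(x))$. Finally, $B_n^a(x,\eps)$ is the set of points $y$ at which every $w\in W_n^a(x)$ is defined and satisfies $|w(y)-w(x)|\le\eps$.

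We need one fact from linear algebra. For a linear map $T$ defined on $\R^q$, with singular values $\tau_1(T)\ge\dots\ge\tau_q(T)$, put $\Pi(T)=\prod_i\max(1,\tau_i(T))$.

\begin{lemma}\label{john}
Let $D'\subset D$ be symmetric convex bodies in $\R^q$, and let $N\ge q$. Let $G:\R^q\to\R^q$ and $B:\R^q\to\R^N$ be linear, with $G([-1,1]^q)\subset D$ and $B(D')\subset[-1,1]^N$. Then $\Pi(BG)\le C(q,N)\vol D/\vol D'$.
\end{lemma}

\begin{proof}
Let $\mathbb B$ be the Euclidean unit ball. John's theorem gives linear maps $H,H'$ with $H\mathbb B\subset D\subset\sqrt qH\mathbb B$ and $H'\mathbb B\subset D'\subset\sqrt qH'\mathbb B$. Write
$$BG=(BH')\,T\,(H^{-1}G),\qquad T=H'^{-1}H.$$
The outer factors have norms at most $\sqrt N$ and $\sqrt q$, so $\Pi(BG)\le C\,\Pi(T)$. Since $D'\subset D$, every singular value of $T$ is at least $q^{-1/2}$. Hence $\Pi(T)\le q^{q/2}|\det T|\le q^q\vol D/\vol D'$.
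\end{proof}

\subsection{Simultaneous reparametrization}

In the next statement it is essential that $C_0$ does not depend on the number of elements of $S$.

\begin{proposition}\label{tree}
For every integer $r\ge2$ there is $C_0=C_0(q,r)\ge1$ such that the following holds for every local system, with $A=C_0L^{2q/r}$. For every small enough $\rho\in(0,\eta]$ there are finite Borel partitions $\CE_0,\CE_1,\dots$ of $X$, each refining the previous one, such that:
\begin{enumerate}
\item each $E\in\CE_n$ lies in the image of a $C^r$ map $\sigma_E:I\to\R^q$, and every $w\in\bigcup_{x\in E}W_n^0(x)$ is defined on $\sigma_E(I)$ and satisfies $[w\circ\sigma_E]_r\le\rho/q$;
\item each atom of $\CE_n$ contains at most $AL^q$ atoms of $\CE_{n+1}$;
\item $\sum_{E\in\CE_n}(\inf_EJ_n^\rho)^{-1}\le\#\CE_0\,A^n$;
\item for every $y\in\R^q$, at most $\#\CE_0\,A^n$ atoms of $\CE_n$ contain a point $x$ with $y\in B_n^\rho(x,\rho)$.
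\end{enumerate}
\end{proposition}

\begin{proof}
Conjugate by $x\mapsto x/\rho$. This leaves the functions $J$ unchanged and multiplies derivatives of order $k$ by $\rho^{k-1}$. So we may assume that $\rho=1$, and that all partial derivatives of $s$ of orders $1,\dots,r$ are at most $L$ on the $1$-neighborhood of $K_s$. In this proof, $C$ denotes constants depending only on $q$ and $r$.

We attach to each $E\in\CE_n$ a map $\sigma_E$ with $E\subset\sigma_E(I)$, and a set of words $W_E$ defined on $\sigma_E(I)$, such that
\begin{equation}\label{ind}
W_n^0(x)\subset W_E\subset W_n^1(x)\quad(x\in E),\qquad[w\circ\sigma_E]_r\le1/q\quad(w\in W_E).
\end{equation}
This implies (1). It also implies that $w(\sigma_E(I))$ has diameter at most $1$ for $w\in W_E$. For $n=0$, cut $X$ into pieces contained in open cubes of side $1/q$, let $\sigma_E$ be a homothety onto such a cube, and let $W_E$ consist of the empty word.

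Given $E\in\CE_n$, write $\sigma=\sigma_E$ and $W=W_E$. We construct the children of $E$. They will all carry the set of words
$$W'=W\cup\bigcup_{z\in E}W_{n+1}^0(z).$$
If $w\in W_{n+1}^0(z)$ with $z\in E$, its proper prefixes belong to $W$. Hence $w$ is $1$-admissible at every point of $\sigma(I)$. Thus $W'\subset W_{n+1}^1(x)$ for $x\in E$, and the chain rule gives $[w\circ\sigma]_r\le CL$ for all $w\in W'$.

\smallskip
$\bullet$ \emph{Taylor approximation.} Cover $I$ by at most $CL^{q/r}$ open subcubes of side $L^{-1/r}$. Fix one of them, and let $\psi$ be the homothety from $I$ onto it. Let $\mathcal F$ be the set of all scalar components of the maps $w\circ\sigma\circ\psi$, $w\in W'$. The derivatives of order $r$ of each $f\in\mathcal F$ are bounded by $C$. If $c$ is the center of $I$, Taylor's formula gives
\begin{equation}\label{taylor}
f=f(c)+T_f+e_f,\qquad\sup|e_f|+[e_f]_r\le C,
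\end{equation}
where $T_f$ is a polynomial of degree less than $r$ vanishing at $c$. The space of such polynomials has a dimension $N=N(q,r)\ge q$.

\smallskip
$\bullet$ \emph{Reduction to $N$ functions.} We use Auerbach's classical device. Among the bases of the span of $\{T_f\}$ that consist of polynomials $T_f$, choose one, $T_{f_1},\dots,T_{f_k}$, whose determinant has maximal modulus. By Cramer's rule, every $T_f$ is a combination of these with coefficients in $[-1,1]$. Put
$$P=(T_{f_1},\dots,T_{f_k},0,\dots,0):\R^q\to\R^N.$$
Then $T_f=\ell_f\circ P$, where $\ell_f$ is a linear form of norm at most $C$. Also $\|DP\|\le CL$ on $I$.

\smallskip
$\bullet$ \emph{Definition of the children.} For a sequence $\Lambda=(\Lambda_1\ge\dots\ge\Lambda_q\ge1)$ of powers of two, put $|\Lambda|=\Lambda_1\cdots\Lambda_q$ and
$$Z_\Lambda=\{t\in I:\ \Lambda_i/2<\max(1,\tau_i(DP(t)))\le\Lambda_i\text{ for all }i\}.$$
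These sets partition $I$. At most $(C\log L)^q\le CL^{q/r}$ of them are nonempty, and those have $|\Lambda|\le CL^q$. By Lemma \ref{sard}, $P(Z_\Lambda)$ is covered by at most $C|\Lambda|$ closed unit cubes $\Delta$ of the integer grid.

For each such $\Delta$, Lemma \ref{YG} covers $I\cap P^{-1}(\Delta)$ by the images of at most $C$ maps $\theta:I\to I$ with $[\theta]_r\le1$ and $[P\circ\theta]_r\le1$. By \eqref{taylor},
$$f\circ\theta=f(c)+\ell_f\circ P\circ\theta+e_f\circ\theta,$$
so $[f\circ\theta]_r\le C$ for \emph{every} $f\in\mathcal F$. After precomposing with a bounded number of homotheties onto small subcubes covering $I$, we may assume that $[f\circ\theta]_r\le1/q$.

To each quadruple $(\psi,\Lambda,\Delta,\theta)$ associate the map $\sigma\circ\psi\circ\theta$ and the set
$$E\cap\sigma\psi\big(Z_\Lambda\cap P^{-1}(\Delta)\cap\theta(I)\big).$$
This set is Borel, because the set in parentheses is a countable union of compact sets. These sets cover $E$. Make them disjoint in any order and discard the empty ones. The result is the family of children $E'$ of $E$, and they satisfy \eqref{ind} at level $n+1$. Write $\Lambda(E')$ for the label of $E'$. By construction,
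\begin{equation}\label{kraft}
\sum_{E'\text{ child of }E}|\Lambda(E')|^{-1}\le CL^{2q/r}.
\end{equation}
Since $|\Lambda(E')|\le CL^q$, this gives (2).

\smallskip
$\bullet$ \emph{Proof of (3).} Let $x$ belong to a child $E'$ with label $\Lambda$, and write $x=\sigma\psi(t)$ with $t\in Z_\Lambda$. By \eqref{ind}, the map $G=D(\sigma\psi)(t)$ sends $[-1,1]^q$ into $D(x,W)$.

Each $f_i$ has the form $u_i\circ\sigma\circ\psi$, where $u_i$ is a component of a word of $W'$. Let $B:\R^q\to\R^N$ have the rows $Du_1(x),\dots,Du_k(x),0,\dots,0$. It sends $D(x,W')$ into $[-1,1]^N$. By \eqref{taylor}, $\|DP(t)-BG\|\le C$, so the singular values of these two maps differ by at most $C$. Lemma \ref{john} gives
$$|\Lambda|\le2^q\,\Pi(DP(t))\le C\,\Pi(BG)\le C\,\frac{J(x,W')}{J(x,W)}.$$
Now let $E_n\in\CE_n$ have ancestors $E_0\supset\dots\supset E_n$. The quotients telescope, and for every $x\in E_n$ we get
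$$\prod_{j=1}^n|\Lambda(E_j)|\le C^nJ(x,W_{E_n})\le C^nJ_n^1(x).$$
By \eqref{kraft}, the sum over $E_n\in\CE_n$ of the inverses of these products is at most $\#\CE_0(CL^{2q/r})^n$. This proves (3).

\smallskip
$\bullet$ \emph{Proof of (4).} Fix $y$. Call an atom of $\CE_n$ \emph{marked} if it contains a point $x$ with $y\in B_n^1(x,1)$. The parent of a marked atom is marked.

Let $E'$ be a marked child of $E$, with data $(\psi,\Lambda,\Delta,\theta)$, and let $x\in E'$ be a point that marks it. Write $x=\sigma\psi(t)$ with $P(t)\in\Delta$. Since $W'\subset W_{n+1}^1(x)$, we have $|u_i(x)-u_i(y)|\le1$. By \eqref{taylor},
$$|T_{f_i}(t)-u_i(y)+f_i(c)|\le C\qquad(1\le i\le k).$$
So, once $\psi$ is given, there are at most $C$ possible cubes $\Delta$. Hence $E$ has at most $CL^{2q/r}$ marked children, and (4) follows by induction.
\end{proof}

\subsection{Proof of Proposition \ref{part}}

We use the charts $\varphi_i$, their transverse coordinates $\pi_i$, the sets $U_i$, and the local systems of Lemma \ref{model}. The system describing paths of length $p$ has $L=e^{\kappa p}$, with $\kappa$ independent of $p$. We take $\kappa$ large enough to serve also in \eqref{growth}.

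Given $\delta$, first choose $r\ge2$ with $2q\kappa/r\le\delta/4$. Then choose $p$ so large that
$$\frac{\log C_0}p\le\frac\delta4,\qquad\frac{2q\kappa}p\le\frac\delta2.$$
Thus $A\le e^{\delta p/2}$. Fix $\rho$ and the partitions $\CE_n$ of Proposition \ref{tree}. Let $\eps_0$ be given by (L3) for $\eps'=\rho$.

Now let $\eps>0$, and let $\eps'$ be given by (L2). From here on, $C$ may depend on everything except $R$ and the points considered. Partition $M$ into finitely many Borel sets $V$, each contained in a chosen $U_i$ and of $\varphi_i$-diameter at most $\eps'$.

Put $n=\lceil R/p\rceil$. Cut $I$ into cubes of side at most $\eps'/\rho$ and take their images under $\sigma_E$. This splits each $E\in\CE_n$ into at most $C$ disjoint Borel pieces $\tilde E$, on which every word of $\bigcup_{x\in E}W_n^0(x)$ varies by at most $\eps'$. Let $\CP_R$ consist of the nonempty sets $V\cap\pi_i^{-1}(\tilde E)$. At most $C$ atoms come from a given $E$.

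\smallskip
(a) This follows from (L2), since $np\ge R$.

\smallskip
(b) If $z=\sigma_E(t)\in E$, then $D\sigma_E(t)$ sends $[-1,1]^q$ into $\rho D(z,W_n^0(z))$. Hence $J_n^0(z)|\det D\sigma_E(t)|\le\rho^q$, and the area formula gives $\int_EJ_n^0\le\rho^q$. We conclude by (L1) and Fubini's theorem.

\smallskip
(c) We have $n(p+2)-R\le2R/p+p+2$. By (L1) and \eqref{growth}, every $x\in V$ satisfies
$$J_n^\rho(\pi_ix)\le CJ_{n(p+2)}(x)\le Ce^{\delta R/2}J_R(x).$$
Now apply (3), together with $A^n\le Ce^{\delta R/2}$.

\smallskip
(d) Put $n'=\lfloor R/(p+2)\rfloor$, so that $0\le n-n'\le2R/p^2+2$. Suppose that $x\in V$ and $y\in B_R(x,\eps_0)$. By (L3), $\pi_iy\in B_{n'}^\rho(\pi_ix,\rho)$. By (4), the atom $\CE_{n'}(\pi_ix)$ is one of at most $CA^{n'}$ atoms determined by $y$. By (2), each of them contains at most $(AL^q)^{n-n'}$ atoms of $\CE_n$. The total is at most
$$CA^nL^{q(n-n')}\le Ce^{\delta R/2}e^{2q\kappa R/p}\le Ce^{\delta R}.$$
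This completes the proof.\qed

\section{The entropy formula}\label{s3}

\subsection{Lower bound for the measure of a ball}

\begin{lemma}\label{low}
Let $\mu$ be a finite Borel measure and let $\delta,\eps>0$. For $\mu$-almost every $x$ and all large $R$,
$$\mu(B_R(x,\eps))\,J_R(x)\ge e^{-2\delta R}.$$
\end{lemma}

\begin{proof}
Take the partitions of Proposition \ref{part}. Suppose that an atom $P$ contains a point $x$ with $\mu(P)J_R(x)<e^{-2\delta R}$. Then $\mu(P)<e^{-2\delta R}/\inf_PJ_R$. By (c), the union of these atoms has measure at most $Ce^{-\delta R}$. The Borel--Cantelli lemma and (a) give the result.
\end{proof}

\subsection{Upper bound for the volume of a ball}

\begin{lemma}\label{up}
Let $\delta>0$, and let $\eps_0$ be as in Proposition \ref{part}. For Lebesgue almost every $x$ and all large $R$,
$$\Leb(B_R(x,\eps_0))\,J_R(x)\le e^{3\delta R}.$$
\end{lemma}

\begin{proof}
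Take the partitions for $\eps=\eps_0$. By Markov's inequality and (b),
$$\Leb\{x:J_R(x)\Leb(\CP_R(x))>e^{\delta R}\}\le e^{-\delta R}\sum_P\Leb(P)\int_PJ_R\le Ce^{-\delta R}.$$
For an atom $P$, consider the open set $P^*=\bigcup_{x\in P}B_R(x,\eps_0)$. By (d), no point lies in more than $Ce^{\delta R}$ of these sets, so $\sum_P\Leb(P^*)\le Ce^{\delta R}$. Therefore the atoms with $\Leb(P^*)>e^{2\delta R}\Leb(P)$ have total volume at most $Ce^{-\delta R}$.

By the Borel--Cantelli lemma, almost every $x$ avoids both exceptional sets for all large $R$. Then
$$\Leb(B_R(x,\eps_0))\le e^{2\delta R}\Leb(\CP_R(x))\le e^{3\delta R}/J_R(x).\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Apply Lemma \ref{low} along sequences $\delta\to0$ and $\eps\to0$. For $\mu$-almost every $x$ and every $\eps>0$, we obtain
$$\liminf_{R\to\infty}\frac1R\log\big(\mu(B_R(x,\eps))J_R(x)\big)\ge0.$$
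This proves (1). For $\mu=\Leb$, Lemma \ref{up} bounds the corresponding upper limit by $3\delta$ whenever $\eps\le\eps_0(\delta)$. Letting $\delta\to0$ along a sequence proves (2).\qed

\section{The integral formula}\label{s4}

\subsection{The two inequalities}

Take the partitions of Proposition \ref{part}. By (a), two points of the same atom are not $(R,\eps)$-separated. With (c) this gives
$$s(R,\eps)\le\#\CP_R\le Ce^{\delta R}\max J_R.$$
Let $Y$ be a maximal $(R,\eps_0)$-separated set. Every $x\in M$ satisfies $y\in B_R(x,\eps_0)$ for some $y\in Y$. Hence (b) and (d) give
$$\int_MJ_R\le C\,\#\CP_R\le Ce^{\delta R}s(R,\eps_0).$$
Since $\delta$ and $\eps$ are arbitrary, both inequalities of Theorem \ref{integral} follow.

\subsection{Equality in codimension one and two}

We show that every dynamical ball carries a definite part of the integral. The method is the classical one of bounding the area of a disc by the lengths of concentric curves.

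\begin{lemma}\label{area}
In a local system with $q\le2$, for all $x$, all $n$ and all $\eps\le\eta$,
$$\int_{B_n^\eta(x,\eps)}J_n^{2\eta}\ge\eps^q/8.$$
\end{lemma}

\begin{proof}
Put $W=W_n^\eta(x)$. Let $\mathcal F$ be the set of components of the maps $w-w(x)$, $w\in W$. On the open set where all of them are defined, put
$$m=\max_{f\in\mathcal F}|f|,\qquad F(y,v)=\max_{f\in\mathcal F}|df_y(v)|.$$
The ball is $\{m\le\eps\}$. Induction on the length of words shows that it is compact, and that $W\subset W_n^{2\eta}(y)$ at each of its points $y$. It is therefore enough to integrate $J(y,W)$.

If $q=1$, then $J(y,W)\ge|m'(y)|$ almost everywhere. The component of $x$ in the ball is an interval, and $m=\eps$ at its ends. So the integral is at least $\eps$.

Let $q=2$. Choose $k$ with $(\#\mathcal F)^{1/2k}\le2$, and put $u=(\sum_ff^{2k})^{1/2k}$. This function is smooth away from $x$, and
$$m\le u\le2m,\qquad|du_y(v)|\le2F(y,v).$$
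Let $a\in(0,\eps)$ be a regular value of $u$. Then $\{u\le a\}$ is a compact surface with boundary. The outer boundary of its component containing $x$ is a Jordan curve $c\subset\{u=a\}$. It bounds a closed disc $\Omega$ containing $x$.

We claim that each $w\in W$ is defined on $\Omega$, with $|w-w(x)|\le\eps$ there. We argue by induction on the length. If the claim holds for the proper prefixes of $w$, then $w$ is $2\eta$-admissible on $\Omega$, hence defined near $\Omega$. Being a local diffeomorphism, $w$ is an open map. So its components attain their extrema over $\Omega$ on $c$, where $m\le\eps$. This proves the claim.

In particular, $\min_cf\le f(x)=0\le\max_cf$ for every $f\in\mathcal F$. Let $\xi$ be the unit tangent to $c$. Then $|f|\le\int_cF(y,\xi)\,d\ell$ on $c$. Since $m\ge a/2$ on $c$, we get
$$\int_cF(y,\xi)\,d\ell\ge a/2.$$
At $y\in c$, choose $f$ with $|df(\xi)|=F(y,\xi)$. The body $D(y,W)$ lies in the parallelogram $\{|df|\le1,\ |du|\le2\}$. Its area is $8/(F(y,\xi)\|\nabla u\|_2)$, so $J(y,W)\ge\frac12F(y,\xi)\|\nabla u\|_2$. Sard's theorem and the coarea formula now give
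$$\int_{\{u\le\eps\}}J(y,W)\,dy\ge\int_0^\eps\frac a4\,da=\frac{\eps^2}8.\qedhere$$
\end{proof}

Let $q\le2$. Fix $p$ and $\eps$, and take the local system of Lemma \ref{model}. Let $\eps'\le\eta$ be given by (L2). Partition $M$ into finitely many sets $V\subset U_i$ of $\varphi_i$-diameter at most $\eps'$.

Let $x,x'\in V$, and put $t=\pi_ix$ and $t'=\pi_ix'$. Suppose that $B_n^\eta(t,\eps'/2)$ and $B_n^\eta(t',\eps'/2)$ share a point $z$. We check by induction on the length that $|w(t)-w(t')|\le\eps'$ for all $w\in W_n^0(t)$. If this holds for the proper prefixes of $w$, then $w$ is $\eta$-admissible at both $t$ and $t'$. So $w(t)$ and $w(t')$ are both within $\eps'/2$ of $w(z)$, as required. The same holds with $t$ and $t'$ exchanged. By (L2), the points $x$ and $x'$ are not $(np,\eps)$-separated.

Thus the points of a separated subset of $V$ give disjoint balls, all contained in $\pi_i(U_i')$. Lemma \ref{area} and (L1) yield
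$$s(np,\eps)\le C\int_MJ_{n(p+2)},$$
with $C$ independent of $n$. As $s(R,\eps)$ is nondecreasing in $R$, we obtain
$$h\le\Big(1+\frac2p\Big)\limsup_{R\to\infty}\frac1R\log\int_MJ_R.$$
Letting $p\to\infty$ ends the proof of Theorem \ref{integral}.\qed

\subsection{Proof of Corollary \ref{cor}}

Let $H_R(x)=\sup\|Dh_\gamma\|$, over the paths from $x$ of length at most $R$. The unit ball of $\|\cdot\|_R$ contains the Euclidean ball of radius $1/H_R$. It lies in the intersection of the Euclidean unit ball with a slab of width $2/H_R$. Hence $H_R/C\le J_R\le H_R^q$, and $\lambda\le\overline\chi\le q\lambda$.

By Markov's inequality and the Borel--Cantelli lemma, almost every $x$ satisfies $J_R(x)\le R^2\int J_R$ for all large $R$. So $\overline\chi\le h$ almost everywhere by Theorem \ref{integral}. Together with Theorem \ref{main}, this gives (1).

For (2), represent the classes by closed forms. Write each form as a finite sum of products of functions and $1$-forms. The pullback of one of these $1$-forms by an element of length at most $R$ is bounded by a fixed constant on the unit ball of $\|\cdot\|_R$. The exterior product of $q$ such covectors therefore has norm at most $CJ_R$. So the pairing is at most $C\int J_R$, and Theorem \ref{integral} applies.\qed

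\section{The entropy is not upper semicontinuous}\label{s5}

We prove Theorem \ref{usc}. For $k\ge2$, put $\beta=2^{1/k}$. Let the three free generators act on $\R\cup\{\infty\}$ by
$$a(x)=\beta x,\qquad b(x)=x+1/k,\qquad c(x)=2x.$$
As $k\to\infty$, the triple converges in $\mathrm{PSL}(2,\R)^3$ to $(\mathrm{id},\mathrm{id},c)$. For the limit action, $J_R\le\sum_{|j|\le R}\|Dc^j\|$. So $\int J_R$ grows at most linearly, and $h=0$ by Theorem \ref{integral}.

Fix $k$ and let $n=km$. For $e\in\{0,1\}^n$, the element $g_e=b^{e_0}a\,b^{e_1}a\cdots b^{e_{n-1}}a$ has length at most $2n$, and
$$g_e(x)=2^mx+\frac1k\sum_{i=0}^{k-1}N_i\beta^i,\qquad N_i=\sum_{l=0}^{m-1}e_{i+kl}2^l.$$
We use Garsia's separation argument \cite{Ga}. The polynomial $t^k-2$ is irreducible. So, for $e\ne e'$, the number $k(g_e(0)-g_{e'}(0))$ is a nonzero algebraic integer of $\mathbb Q(\beta)$. Its conjugates have modulus at most $k2^{m+1}$, and its norm is a nonzero integer. Hence
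$$|g_e(0)-g_{e'}(0)|\ge k^{-1}(2k)^{1-k}\,2^{m-n}.$$
Choose an integer $j_k$ with $2^{-j_k}<k^{-1}(2k)^{1-k}$. The $2^n$ intervals $g_ec^{-n-j_k}[0,1]$ have length $2^{m-n-j_k}$, so they are disjoint.

Each of them is sent onto $[0,1]$ by an element of length at most $3n+j_k$. That element sends its midpoint to $1/2$, and the other midpoints outside $[0,1]$. Thus $s(3n+j_k,\eps)\ge2^n$ for some $\eps$ independent of $n$. Therefore $h\ge\frac13\log2$ for every $k$.\qed

\appendix
\section{Classical results on polynomials and holonomy}\label{app}

\subsection{Two lemmas of Yomdin and Gromov}

In both lemmas, $N\ge q$ and $P:\R^q\to\R^N$ is a polynomial map of degree at most $r$. The constant $C$ depends only on $q$, $N$ and $r$.

\begin{lemma}[Algebraic lemma]\label{YG}
For every closed unit cube $\Delta\subset\R^N$, there are at most $C$ maps $\theta:I\to I$ of class $C^r$, with $[\theta]_r\le1$ and $[P\circ\theta]_r\le1$, whose images cover $I\cap P^{-1}(\Delta)$.
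\end{lemma}

This is the Yomdin--Gromov parametrization theorem \cite{Y87,Gr}, applied to the graph of $P$ over $I\cap P^{-1}(\Delta)$. Complete proofs are in \cite{Bu08,PW}. Charts of smaller dimension are regarded as constant in the remaining variables.

\begin{lemma}[Quantitative Sard theorem]\label{sard}
Let $\Lambda_1\ge\dots\ge\Lambda_q\ge0$. The set
$$\{P(t):\ t\in I,\ \tau_i(DP(t))\le\Lambda_i\text{ for all }i\}$$
can be covered by at most $C(1+\Lambda_1+\Lambda_1\Lambda_2+\dots+\Lambda_1\cdots\Lambda_q)$ balls of radius $1$.
\end{lemma}

See \cite{Y83} and \cite[Chapter 7]{YC}.

\subsection{Holonomy in charts}

Fix finitely many foliated charts $\varphi_i:\tilde U_i\to(-3,3)^{\dim M}$, each the restriction of a larger chart. Let $U_i\subset U_i'$ be the preimages of $(-1,1)^{\dim M}$ and $(-2,2)^{\dim M}$. We require that the $U_i$ cover $M$, and that straight segments in plaques have length at most $1$. In case (G) we use ordinary charts, and plaques are points.

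Let $\pi_i:\tilde U_i\to\R^q$ be the transverse coordinate, translated so that the ranges are at mutual distance greater than $1$. Put $X=\bigcup_i\pi_i(\overline{U_i})$.

\begin{lemma}\label{model}
There is $\kappa\ge1$ such that, for every integer $p\ge1$, there is a local system on $X$ with $L=e^{\kappa p}$, $\eta<1$, and the following properties. All constants are independent of $n$, $x$ and $y$.
\begin{enumerate}
\item[(L1)] $J_{np}(x)\le CJ_n^0(\pi_ix)$ for $x\in U_i$, and $J_n^{2\eta}(\pi_ix)\le CJ_{n(p+2)}(x)$ for $x\in U_i'$.
\item[(L2)] For every $\eps>0$, every small enough $\eps'>0$ has this property. If $x,y\in U_i$, $|\varphi_ix-\varphi_iy|\le\eps'$ and $\pi_iy\in B_n^0(\pi_ix,\eps')$, then $y\in B_{np}(x,\eps)$.
\item[(L3)] For every $\eps'>0$ there is $\eps_0>0$ with this property. If $x\in U_i$ and $y\in B_{n(p+2)}(x,\eps_0)$, then $y\in\tilde U_i$ and $\pi_iy\in B_n^{2\eta}(\pi_ix,\eps')$.
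\end{enumerate}
\end{lemma}

\begin{proof}
Consider case (F). Let $\gamma$ be a path of length at most $p$ from $\overline{U_i}$ to $\overline{U_j}$. A chain of plaques along $\gamma$ defines a holonomy map $s$ on a neighborhood $U_s$ of $\pi_i\gamma(0)$. If $U_s$ is small, it also gives a continuous family of paths $\gamma_t$, $t\in U_s$. The path $\gamma_t$ has length at most $p+1$, and goes from the plaque $t$ of $U_i'$ to the plaque $s(t)$ of $U_j'$. Leafwise curves uniformly close to these follow the same chain of charts, so their holonomy is also $s$.

The paths $\gamma$ with constant speed form a compact set. So there are finitely many such maps $s$, and compact sets $K_s\subset U_s$, such that the holonomy of every $\gamma$ is the germ of some $s$ at a point of $K_s$. Choose $\eta$ small. Linear holonomy grows at most exponentially with length, and the charts have bounded distortion. Hence $\|Ds\|\le e^{\kappa p}$ with $\kappa$ independent of $p$.

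Compactness also gives two uniform statements.
\begin{itemize}
\item[(i)] Given $\eps$, let $\eps'$ be small and let $|\varphi_iy-\varphi_i\gamma(0)|\le\eps'$. Then $\gamma$ is $\eps$-shadowed from $y$ by a curve ending on the plaque $s(\pi_iy)$, at the point having the same leaf coordinate as the end of $\gamma$.
\item[(ii)] Let $\eps_0$ be small and let $t$ be within $2\eta$ of $K_s$. Then any leafwise curve that $\eps_0$-shadows $\gamma_t$ goes from a plaque $t'\in U_s$ to the plaque $s(t')$. Any leafwise curve that $\eps_0$-shadows a segment in a plaque of $U_j'$ stays in one plaque of $\tilde U_j$.
\end{itemize}

Take a path of length at most $np$ from $x\in U_i$. Cut it into $n$ paths of length at most $p$, and choose sets $U_j$ containing their endpoints. This produces a word of $W_n^0(\pi_ix)$ with the same holonomy, which proves the first inequality of (L1). Applying (i) to the pieces in turn proves (L2). Indeed, at each junction the leaf coordinates agree and the transverse coordinates differ by at most $\eps'$.

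Conversely, let $x\in U_i'$ and $w\in W_n^{2\eta}(\pi_ix)$. Join the corresponding paths $\gamma_t$ by segments in plaques. This gives a path from $x$, of length at most $n(p+2)$, with holonomy $w$. The second inequality of (L1) follows. If this path is $\eps_0$-shadowed from $y$, then (ii) shows that $w$ is defined at $\pi_iy$, and that the shadow ends on the plaque $w(\pi_iy)$. So $|w(\pi_iy)-w(\pi_ix)|\le C\eps_0$, which proves (L3).

In case (G), let $S$ consist of the maps $s=\pi_j\circ g\circ\pi_i^{-1}$ with $|g|\le p$, on their natural domains. Put $K_s=\pi_i(\overline{U_i}\cap g^{-1}\overline{U_j})$, and discard $s$ if this set is empty. Take $\eta$ so small that $s$ sends the $3\eta$-neighborhood of $K_s$ into $\pi_j(U_j')$. The same argument applies, with products of group elements in place of concatenations of paths.
\end{proof}

\begin{thebibliography}{GLW}

\bibitem[BOB]{BOB} S. Ben Ovadia and D. Burguet, \emph{Generalized $u$-Gibbs measures for $C^\infty$ diffeomorphisms}, arXiv:2506.18238.

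\bibitem[Bi]{Bi} A. Bi\'s, \emph{An analogue of the variational principle for group and pseudogroup actions}, Ann. Inst. Fourier 63 (2013).

\bibitem[BCV]{BCV} A. Bi\'s, M. Carvalho and P. Varandas, \emph{Variational principle for the Carath\'eodory--Pesin entropy of foliations}, arXiv:2610.34557.

\bibitem[BR]{BR} R. Bowen and D. Ruelle, \emph{The ergodic theory of Axiom A flows}, Invent. Math. 29 (1975).

\bibitem[BK]{BK} M. Brin and A. Katok, \emph{On local entropy}, Lecture Notes in Math. 1007, Springer, 1983.

\bibitem[Bu08]{Bu08} D. Burguet, \emph{A proof of Yomdin--Gromov's algebraic lemma}, Israel J. Math. 168 (2008).

\bibitem[Bu20]{Bu20} D. Burguet, \emph{Entropy of physical measures for $C^\infty$ dynamical systems}, Comm. Math. Phys. 375 (2020).

\bibitem[Bu24]{Bu24} D. Burguet, \emph{SRB measures for $C^\infty$ surface diffeomorphisms}, Invent. Math. 235 (2024).

\bibitem[Buz]{Buz} J. Buzzi, \emph{Intrinsic ergodicity of smooth interval maps}, Israel J. Math. 100 (1997).

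\bibitem[DQ]{DQ} C. Dong and Q. Qiao, \emph{Slow entropy for abelian actions}, arXiv:1406.6423.

\bibitem[Ga]{Ga} A. Garsia, \emph{Arithmetic properties of Bernoulli convolutions}, Trans. Amer. Math. Soc. 102 (1962).

\bibitem[GLW]{GLW} \'E. Ghys, R. Langevin and P. Walczak, \emph{Entropie g\'eom\'etrique des feuilletages}, Acta Math. 160 (1988), 105--142.

\bibitem[Gr]{Gr} M. Gromov, \emph{Entropy, homology and semialgebraic geometry}, Ast\'erisque 145--146 (1987).

\bibitem[Hu88]{Hu88} S. Hurder, \emph{Ergodic theory of foliations and a theorem of Sacksteder}, Lecture Notes in Math. 1342, Springer, 1988.

\bibitem[Hu09]{Hu09} S. Hurder, \emph{Classifying foliations}, Contemp. Math. 498 (2009); arXiv:0804.1240.

\bibitem[Ko]{Ko} O. Kozlovski, \emph{An integral formula for topological entropy of $C^\infty$ maps}, Ergodic Theory Dynam. Systems 18 (1998).

\bibitem[Pe]{Pe} Ya. Pesin, \emph{Characteristic Lyapunov exponents and smooth ergodic theory}, Russian Math. Surveys 32 (1977).

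\bibitem[PW]{PW} J. Pila and A. Wilkie, \emph{The rational points of a definable set}, Duke Math. J. 133 (2006).

\bibitem[Ru]{Ru} D. Ruelle, \emph{An inequality for the entropy of differentiable maps}, Bol. Soc. Brasil. Mat. 9 (1978).

\bibitem[Y83]{Y83} Y. Yomdin, \emph{The geometry of critical and near-critical values of differentiable mappings}, Math. Ann. 264 (1983).

\bibitem[Y87]{Y87} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987).

\bibitem[YC]{YC} Y. Yomdin and G. Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, 2004.

\end{thebibliography}
\end{document}
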